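\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\J}{\mathcal J}
\newcommand{\D}{\mathcal D}
\DeclareMathOperator{\mes}{mes}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tr}{Tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Effective Cantor spectrum and towers of exponentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an effective Cantor spectrum theorem for analytic one-frequency Schr\"odinger operators with positive Lyapunov exponent, at every irrational frequency. For Diophantine frequencies, every energy interval of small length $\delta$ contains a gap of length at least $1/\exp_K(\delta^{-C})$, where $K$ bounds the acceleration and $\exp_K$ is the $K$-fold iterated exponential. The height of this tower is optimal. For almost every potential, a matching upper bound holds near all supercritical spectral energies outside a set of Hausdorff dimension zero. The lower bound comes from a variation of the Fuglede--Kadison determinant in the direction of a long hopping term. The upper bound comes from a separation property of the turning points of the complexified Lyapunov exponent.
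\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\omega$ be irrational, let $V$ be real analytic on $\T=\R/\Z$, and let
\begin{align*}
 [H(x)u](j)=-u(j-1)-u(j+1)+V(x+j\omega)u(j)
\end{align*}
act on $\ell^2(\Z)$. We write $\Sigma$ for the spectrum, $L(E)$ for the Lyapunov exponent, $\kappa(E)$ for the acceleration, and $\mathcal O_+=\{E\in\R:L(E)>0\}$. The gaps near an energy $E$ are measured by
\begin{align*}
 g(E,\delta)=\max_{|E'-E|\le\delta}\dist(E',\Sigma).
\end{align*}
To say that $\Sigma\cap\mathcal O_+$ has empty interior is to say that $g(E,\delta)>0$ for all $E\in\mathcal O_+$ and $\delta>0$. We are concerned with the size of $g$.

Let $Q(s)$ be the least continued fraction denominator of $\omega$ that is at least $s$, and put
\begin{align*}
 T(X)=\exp\bigl(Q(Q(X^{41})^6)^4\bigr).
\end{align*}
The $K$-fold iterates of $T$ and $\exp$ are denoted by $T^K$ and $\exp_K$. We call $\omega$ Diophantine if, for some $c_\omega>0$ and $\tau\ge1$,
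\begin{align}\label{eq:DC}
 \|k\omega\|_\T\ge c_\omega|k|^{-\tau},\qquad k\in\Z\setminus\{0\}.
\end{align}

\begin{theorem}\label{thm:lower}
Let $V$ be real analytic and $\omega$ irrational. Let $\J\subset\mathcal O_+$ be a compact interval and $K=\max_\J\kappa$. For all sufficiently small $\delta$ and all $E\in\J$,
\begin{align*}
 g(E,\delta)\ge\bigl(T^K(1/\delta)\bigr)^{-2}.
\end{align*}
If $\omega$ satisfies \eqref{eq:DC}, then $g(E,\delta)\ge1/\exp_K(\delta^{-1000\tau^2})$.
\end{theorem}

A resonance at distance $k$ is expected to open a gap that is exponentially small in $k$. One might therefore hope to replace the tower by a single exponential. This is false, and in fact no level of the tower can be removed. Given a real analytic $V_0$ and $\varepsilon_0,\beta>0$, let
\begin{align}\label{eq:random}
 V_t(x)=V_0(x)+\varepsilon_0\sum_{k\ge0}e^{-\beta k}\bigl(t_k\cos2\pi kx+t_k'\sin2\pi kx\bigr),
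\end{align}
where the $t_k,t_k'$ are independent and uniformly distributed in $[-1,1]$.

\begin{theorem}\label{thm:upper}
Let $\omega$ satisfy \eqref{eq:DC} and let $V=V_t$.
\begin{enumerate}
\item For almost every $t$, the following holds for all $E\in\Sigma\cap\mathcal O_+$ outside a set of Hausdorff dimension zero. There is $c>0$ such that, for all sufficiently small $\delta$,
\begin{align*}
 \frac1{\exp_{\kappa(E)}(\delta^{-1000\tau^2})}\le g(E,\delta)\le\frac1{\exp_{\kappa(E)}(\delta^{-c})}.
\end{align*}
\item Let $K\ge1$ and $V_0=4\cos2\pi Kx$. If $\varepsilon_0$ is small in terms of $K,\beta,\omega$, then for every $t$ the set $\{E\in\Sigma\cap\mathcal O_+:\kappa(E)=K\}$ has Lebesgue measure at least $3$.
\end{enumerate}
\end{theorem}

Thus the acceleration of a typical operator can be read off from the set $\Sigma$. Some potentials have to be excluded in (1). Indeed, $4\cos2\pi Kx$ has acceleration $K$ on its spectrum, but it defines an almost Mathieu operator with frequency $K\omega$, to which Theorem~\ref{thm:lower} applies with a single exponential. We prove optimality only for the height of the tower, and only for Diophantine $\omega$. The exponents $c$ and $1000\tau^2$ are not matched.

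For the almost Mathieu operator, Cantor spectrum is due to Puig~\cite{Puig} for Diophantine frequencies and noncritical coupling, and to Avila and Jitomirskaya~\cite{AJ} in general. Estimates for the lengths of its gaps can be found in~\cite{LYZZ,GYZ}. For general analytic potentials with positive Lyapunov exponent, Goldstein and Schlag~\cite{GS11} constructed a dense family of gaps for almost every frequency. Ge, Jitomirskaya, and You removed the restriction on the frequency, first for Type~I operators~\cite{GJY} and then throughout $\mathcal O_+$~\cite{GJYsuper}. Han, Schlag, and Yang~\cite{HSY} gave a proof without duality for every Diophantine frequency.

The last two papers are the closest to ours. Both derive a contradiction from an interval in the spectrum, and their main theorems contain no bound on gap lengths. Since $\Sigma$ has no isolated points, Theorem~\ref{thm:lower} implies both of these theorems. Our proof uses neither.

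Positivity of $L$ cannot simply be dropped: Argentieri and Avila have announced subcritical examples with spectral intervals, as reported in~\cite{GJYsuper}. Collapsed gaps and strata of higher acceleration are studied by Li, Wang, Wang, and Zhou~\cite{LWWZ}. We include Theorem~\ref{thm:upper}(2) only to show that every height occurs in (1).

\subsection{Outline of the proof}

The plan of reaching a gap by lowering the acceleration one step at a time is described in the introduction of~\cite{HSY}. We carry it out with estimates, by a different mechanism.

Let $L(y,E)$ be the Lyapunov exponent at phase $x+iy$, and suppose that it is almost affine in $y\in[0,y_0]$ for all $E$ in an interval. Convexity in $y$ survives when a hopping term $sW$ is added to $H$, if $L$ is replaced by the Fuglede--Kadison determinant. The defect of affinity is therefore almost minimal at $s=0$, and its derivative in $s$ almost vanishes. It follows that an average of the Green's function $G(x,E;q,0)$ continues analytically across the interval, up to a small error. This replaces the reflectionless identity that~\cite{GJY,GJYsuper} obtain from Kotani theory for the dual operator. The average has size about $e^{-qL(E)}$. However, $-L$ is strictly superharmonic across the spectrum, and this is a contradiction. Section~\ref{sec:drop} makes the argument quantitative. Each step lowers the slope of $L(\cdot,E)$ and costs one exponential.

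For the upper bound, we consider an energy in a gap close to an energy of acceleration $K$. There $L(\cdot,E)$ has $K$ small turning points. In Section~\ref{sec:turning} we relate these to nonreal zeros of Dirichlet determinants, in the spirit of~\cite{HS}, and show that the largest one is exponentially small in a power of $1/\delta$. In Section~\ref{sec:separation} we show that two small turning points of comparable size force two independent resonances. This is an event of codimension two, which a typical potential avoids at all energies. Hence each turning point lies an exponential level below the next one. Section~\ref{sec:final} concludes.

Those sections use the choice of intervals with good edges from~\cite{GS08} and the count of singular regions from~\cite[Lemma~5.3]{HSY}. Related descriptions of the resonant phases appear in~\cite{GJ}.

\section{Preliminaries}

We fix a small $\varrho>0$ such that $V$ is holomorphic and bounded for $|\Im z|\le8\varrho$. Let $M_V\ge1$ bound $|V'|$ for $|\Im z|\le4\varrho$. The closed disk of center $z$ and radius $r$ is $\D(z,r)$, and distances between phases are taken in $\C/\Z$. Constants $c,C>0$ may change from line to line. They never depend on the large parameters $X,q,n,m,N$.

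\subsection{Lyapunov exponents and acceleration}

For an interval $\Lambda\subset\Z$ let $H_\Lambda$ be the Dirichlet restriction, and set $P_\Lambda=\det(H_\Lambda-E)$, $P_\varnothing=1$, $P_n=P_{[1,n]}$, and $G_\Lambda=(H_\Lambda-E)^{-1}$. By Cramer's rule,
\begin{align}\label{eq:cramer}
 G_{[a,b]}(i,j)=G_{[a,b]}(j,i)=P_{[a,i-1]}P_{[j+1,b]}/P_{[a,b]},\qquad i\le j.
\end{align}
Up to signs, the transfer matrix $M_n(z,E)$ has entries $P_{[1,n]}$, $P_{[2,n]}$, $P_{[1,n-1]}$, $P_{[2,n-1]}$. For $E\in\C$ put
\begin{align*}
 L_n(y,E)=\frac1n\int_\T\log\|M_n(x+iy,E)\|\,dx,\quad L(y,E)=\inf_nL_n(y,E),\quad\kappa(y,E)=\frac{\partial_y^+L(y,E)}{2\pi}.
\end{align*}
Then $L(E)=L(0,E)$, $\kappa(E)=\kappa(0,E)$, and $L(-y,E)=L(y,\bar E)$. The functions $L_n$ and $L$ are convex in $y$, hence uniformly Lipschitz for $|y|\le4\varrho$. We use the following known facts.
\begin{itemize}
\item $L$ is jointly continuous in $(V,y,E)$ \cite{BJ,JKS}.
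\item $\kappa(y,E)\in\Z$, and $\kappa(E)\ge1$ on $\Sigma\cap\mathcal O_+$ \cite[Theorems~5 and~6]{Avila}, \cite{Johnson}.
\item $L(E)=\int\log|E-\lambda|\,d\nu(\lambda)$, where $\nu$ is the density of states measure (Thouless formula).
\item If $q$ is a denominator of $\omega$, then $|\sum_{j=0}^{q-1}\varphi(x+j\omega)-q\int\varphi|\le\operatorname{Var}\varphi$ (Denjoy--Koksma).
\end{itemize}
For real $E$, a number $y>0$ is a \emph{turning point} if $\kappa(\cdot,E)$ jumps at $y$. Turning points are counted with multiplicity equal to the jump.

\subsection{Determinants in infinite volume}

A family $B(z)$ of operators is \emph{covariant} if $B(z+\omega)(i,j)=B(z)(i+1,j+1)$. We write $B_y$ for the family $x\mapsto B(x+iy)$, and
\begin{align*}
 \|B_y\|=\sup_x\|B(x+iy)\|,\qquad\Tr B_y=\int_\T B(x+iy)(0,0)\,dx.
\end{align*}
This is a trace. Along a $C^1$ path of invertible families, the derivative of $\Tr\log|B|$ is $\Re\Tr(B^{-1}\dot B)$, see~\cite{FK}. We set $G_y(E)=(H_y-E)^{-1}$ and denote its entries by $G(x+iy,E;i,j)$.

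\begin{lemma}\label{lem:FK}
Let $W$ be a holomorphic covariant family of finite range, and let $B=H+sW-E$ with $s,E\in\C$. There is a convex function $\lambda(y)\in[-\infty,\infty)$ with these properties.
\begin{enumerate}
\item $\lambda(y)\le\Tr\log|B_y|$, with equality if $B_y$ is invertible.
\item $\lambda'(y)$ is locally constant in $(y,E,s)$ on the set where $B_y$ is invertible.
\item If $s=0$ and $B_y$ is invertible, then $\lambda(y)=L(y,E)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $d_n(z)$ be the determinant of the compression of $B(z)B(z)^*$ to $[1,n]$, and let
\begin{align*}
 \lambda(y)=\limsup_{n\to\infty}\frac1{2n}\int_\T\log d_n(x+iy)\,dx.
\end{align*}
By the Cauchy--Binet formula, $d_n$ is a finite sum of squared moduli of holomorphic functions. So $\log d_n$ is subharmonic and $\lambda$ is convex.

If $A\ge c>0$ is covariant and of finite range, the averaged logarithmic determinant of its compression to $[1,n]$ is $n\Tr\log A+o(n)$. This follows by approximating the logarithm by polynomials. Applying it to $B_yB_y^*+\epsilon$ and, in the invertible case, to $B_yB_y^*$ gives (1).

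Consider the family $x\mapsto B(x+z)$. The quantity $\Tr(B^{-1}\partial_zB)$ is holomorphic in $(z,E,s)$. Its real part is the derivative of $\Tr\log|B|$ in $\Re z$, which is zero. It is therefore locally constant, and its imaginary part is $-\lambda'$. This proves (2).

For $s=0$, the rows $1,\dots,n$ of $H-E$ occupy the columns $0,\dots,n+1$. Deleting the columns $i<j$ leaves the determinant $\pm P_{[i+1,j-1]}$. Hence $d_n=\sum_{i<j}|P_{[i+1,j-1]}|^2\ge\|M_n\|^2$. Also $d_n\le e^{2nL(y,E)+o(n)}$, by the uniform upper bound for cocycles over irrational rotations~\cite{Furman}. This gives (3).
\end{proof}

We record two consequences. If $\|G_y(E)\|\le X$, then
\begin{align}\label{eq:stable}
 \|G_y(E')\|\le2X,\qquad\kappa(y,E')=\kappa(y,E)\qquad\text{for }|E'-E|\le1/(2X),
\end{align}
and on this disk $L(y,\cdot)$ is harmonic with gradient at most $2X$. Secondly, for $|y|\le\varrho$,
\begin{align}\label{eq:flat}
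 L(y,E)=L(E)\qquad\text{if }M_V|y|<\dist(E,\Sigma).
\end{align}
Indeed, this set of $(y,E)$ is connected, $H_y-E$ is invertible on it, and $\kappa(y,E)\to0$ as $E\to\infty$.

\subsection{The Green's function at a return time}

Let $\mathbf G_j(z,E)$ be the $2\times2$ matrix with entries $G(z,E;j+a,b)$, where $a\in\{0,1\}$ and $b\in\{-1,0\}$. We give it the Hilbert--Schmidt norm.

\begin{lemma}\label{lem:DK}
Let $E$ lie in a bounded set, $|y|\le\varrho$, and $\|G_y(E)\|\le X$ with $X\ge1$. For every denominator $q$ and every $x$,
\begin{align*}
 \bigl|\log\|\mathbf G_q(x+iy,E)\|+qL(y,E)\bigr|\le CX^2.
\end{align*}
\end{lemma}

\begin{proof}
Let $\psi_\pm$ be the solutions that are square summable at $\pm\infty$. For $j\ge0$, the entries of $\mathbf G_j$ are $\psi_+(j+a)\psi_-(b)$ divided by the Wronskian. It follows that $\|\mathbf G_0\|,\|\mathbf G_1\|\ge c$, and that
\begin{align*}
 \log\|\mathbf G_q\|=\log\|\mathbf G_0\|+\sum_{j=0}^{q-1}\varphi(x+j\omega),\qquad\varphi=\log\frac{\|\mathbf G_1\|}{\|\mathbf G_0\|}.
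\end{align*}
The resolvent identity gives $|\varphi'|\le CX^2$. The number $\int\varphi$ is the growth rate of the decaying solution $\psi_+$, so it equals $-L(y,E)$ by Oseledets' theorem. Now apply the Denjoy--Koksma inequality.
\end{proof}

\subsection{A lower bound for the density of states}

\begin{lemma}\label{lem:dos}
If $E\in\Sigma$ and $0<r<1$, then $\nu([E-r,E+r])\ge cr^2$.
\end{lemma}

\begin{proof}
Choose a unit vector $\psi$ with $\|(H(0)-E)\psi\|\le r/8$. Let $\chi_k$ be the integer translates of a tent function of height $1$ and width $l$. Then $\sum_k\|\chi_k\psi\|^2\asymp l$ and $\sum_k\|[H(0),\chi_k]\psi\|^2\le C/l$. For $l=C/r$, some normalized $\chi_k\psi$ therefore has residual at most $r/4$ for $H(0)-E$. The residual is at most $r/2$ for $H(x)-E$ when $|x|\le r/(4M_V)$. For these $x$, the spectral projection of $H(x)$ onto $[E-r,E+r]$ has trace at least $3/4$ over the support of $\chi_k$. Integrate in $x$, as in~\cite[Lemma~7.1]{HSY}.
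\end{proof}

\section{Lowering the acceleration}\label{sec:drop}

In this section $\omega$ is any irrational number, and $\J\subset\mathcal O_+$ is a compact interval on which $L\ge L_*>0$.

\subsection{Resolvent bounds at most heights}

The idea that cocycles behave uniformly well at most imaginary parts of the phase is from~\cite{AJS}. We need a quantitative form.

\begin{lemma}\label{lem:heights}
Let $q$ be a large denominator and $E\in\J$. Then $\|G_y(E)\|\le\exp(q^4)$ for all $y\in[0,\varrho]$ outside a set of measure $\exp(-q^{1/5})$.
\end{lemma}

\begin{proof}
Let $u_n=n^{-1}\log\|M_n\|$. By~\cite[Lemma~4]{BJ}, for $0<\epsilon<1$ and $n>C\epsilon^{-2}q$,
\begin{align*}
 \mes\{x:|u_n(x+iy)-L_n(y,E)|>\epsilon\}<e^{-c\epsilon q}.
\end{align*}
The proof there uses only that $u_n$ is bounded, subharmonic and invariant under $\omega$ up to $C/n$. So it holds uniformly for $|y|\le2\varrho$; see also~\cite{JKS}.

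Take $\epsilon=q^{-1/2}$ and $n\ge q^3$. The sub-mean value property on disks of radius $1/q$ gives $u_n\le L_n+C\epsilon$. Cover the strip $0\le\Im z\le\varrho$ by $Cq^2$ disks of radius $1/q$ with $u_n\ge L_n-\epsilon$ at their centers. On each concentric disk of radius $6/q$, apply Cartan's estimate to the entry of $M_n$ that is largest at the center. It gives $u_n\ge L_n-Cq^{-1/4}$ on the smaller disk, outside disks of total radius $\exp(-q^{1/4})$. Thus
\begin{align}\label{eq:uniform}
 \sup_x|u_n(x+iy)-L_n(y,E)|\le Cq^{-1/4}
\end{align}
for $y$ outside a set of measure $Cq^2\exp(-q^{1/4})$.

Remove these sets for $n=2^jq^3$, $0\le j\le j_0$, where $j_0$ is a large constant. For each remaining $y$, pigeonholing gives one such $n$ with $j<j_0$ and $L_n-L_{2n}\le L_*/10$. By \eqref{eq:uniform} at scale $2n$, each site $i$ has an interval $I(i)$ with $|P_{I(i)}|\ge e^{2nL_{2n}-o(n)}$. Here $I(i)$ is $[i-n+1,i+n]$, possibly with endpoints removed. By \eqref{eq:cramer} and \eqref{eq:uniform} at scale $n$, the entries of $G_{I(i)}$ from $i$ to the two endpoints are at most $e^{-nL_*/2}$. All its entries are at most $e^{Cn}$.

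Let $\Gamma$ be the matrix whose $i$th row is $G_{I(i)}(i,\cdot)$, extended by zero. Then $\|\Gamma(H-E)-1\|\le Cne^{-nL_*/2}$. So $H-E$ has a left inverse of norm at most $e^{Cn}$. Being equal to its transpose, it is invertible.
\end{proof}

\subsection{The main step}

\begin{proposition}\label{prop:drop}
There is $C_0$ such that the following holds for all large $X$. Suppose that
\begin{align*}
 E_0\in\Sigma\cap\J,\qquad1/X\le y_0\le\varrho,\qquad\|G_{y_0}(E_0)\|\le X,
\end{align*}
and let $q\ge X^{40}$ be a denominator. Then there is a real $E$ with $|E-E_0|\le X^{-2}$ and
\begin{align*}
 \kappa(y,E)\le\kappa(y_0,E_0)-1\qquad\text{for }0\le y\le e^{-C_0q}.
\end{align*}
\end{proposition}

\begin{proof}
Let $k=\kappa(y_0,E_0)$, so that $1\le k\le C$. Put $\D_0=\D(E_0,X^{-2})$ and $J=\D_0\cap\R$. By \eqref{eq:stable}, the function
\begin{align*}
 u(E)=L(E)-\tfrac12\bigl(L(y_0,E)+L(-y_0,E)\bigr)+2\pi ky_0
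\end{align*}
is subharmonic near $\D_0$ and bounded by $C$. On $J$ it equals $2\pi\int_0^{y_0}(k-\kappa(y,E))\,dy$, and the integrand is a nonincreasing integer in $[0,k]$.

Choose $\epsilon=e^{-C_1q}$ with $C_1$ so large that $\epsilon^{1/4}\le e^{-q(1+L)}$ on $\D_0$. It suffices to find a point of $J$ where $u>\epsilon$. Assume instead that
\begin{align}\label{eq:assume}
 u\le\epsilon\quad\text{on }J.
\end{align}
Put $r=X^{-4}$, $\D_1=\D(E_0,r)$, and $E_1=E_0+ir/2$. Harmonic measure in the two halves of $\D_0$ gives $u\le\epsilon+CX^2|\Im E|\le CX^{-2}$ on $\D_1$. There we also have $|L(y_0,E)-L(-y_0,E)|\le CX^{-3}$. Therefore
\begin{align}\label{eq:gain}
 L(\pm y_0,E)\ge L(E)+1/X,\qquad E\in\D_1.
\end{align}

\emph{Step 1: the perturbation.} For $|y|\le r/(4M_V)$ we have $\|G_y(E_1)\|\le4X^4$, and $L(y,E_1)=L(E_1)$ by \eqref{eq:flat}. By Lemma~\ref{lem:DK}, the $j$th Fourier coefficient of $\mathbf G_q(\cdot,E_1)$ is at most $\exp(-qL(E_1)+CX^8-c|j|X^{-4})$. On the other hand, $\|\mathbf G_q(0,E_1)\|\ge\exp(-qL(E_1)-CX^8)$. So there are an entry $G(\cdot,E_1;i_1,i_2)$ of $\mathbf G_q$ and a function $w=\cos2\pi jx$ or $\sin2\pi jx$, with $|j|\le X^{13}$, such that
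\begin{align*}
 \Bigl|\int_\T w(x)G(x,E_1;i_1,i_2)\,dx\Bigr|\ge\exp(-qL(E_1)-X^9).
\end{align*}
Let $W(z)$ have the entry $w(z+l\omega)$ at $(l+i_1,l+i_2)$ and at $(l+i_2,l+i_1)$ for each $l\in\Z$, and no other entries. It is covariant and self-adjoint for real $z$. Moreover $\|W_0\|\le2$ and $\|W_{\pm y_0}\|\le\exp(X^{14})$. Define
\begin{align*}
 a(E)=\Tr\bigl(W_0G_0(E)\bigr),\qquad b(E)=\tfrac12\sum_\pm\Tr\bigl(W_{\pm y_0}G_{\pm y_0}(E)\bigr).
\end{align*}
The function $a$ is holomorphic off $\R$. The function $b$ is holomorphic on $\D_0$ and equals $\Re\Tr(W_{y_0}G_{y_0})$ on $J$. By covariance, $\Tr(W_yG_y)$ is twice the integral of $w\,G(\cdot,E;i_1,i_2)$ at height $y$. Hence Lemma~\ref{lem:DK} and \eqref{eq:gain} give, on $\D_1$,
\begin{gather}
 |a(E_1)|\ge e^{-qL(E_1)-X^9},\qquad|b(E)|\le e^{-qL(E)-X^{38}},\label{eq:ab}\\
 |a(E)|\le\min\bigl\{2|\Im E|^{-1},\ \exp(-qL(E)+C|\Im E|^{-2})\bigr\}.\label{eq:a}
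\end{gather}

\emph{Step 2: the variation.} For $E\in J$ and real $s$ with $|s|\le\sqrt\epsilon$, the family $H_{y_0}+sW_{y_0}-E$ has an inverse of norm at most $4X$. By Lemma~\ref{lem:FK}, the associated convex function $\lambda$ has slope $2\pi k$ at $y_0$. It lies above its tangent there, so
\begin{align*}
 \Theta(E,s):=\Tr\log|H_0+sW_0-E|-\Tr\log|H_{y_0}+sW_{y_0}-E|+2\pi ky_0\ge0.
\end{align*}
Also $\Theta(E,0)=u(E)$. Let $f\ge0$ be smooth and supported in $J$, and put $\phi(s)=\int f(E)\Theta(E,s)\,dE$. Then $\phi\ge0$, and $\phi(0)\le\epsilon\|f\|_\infty$ by \eqref{eq:assume}.

The first term of $\phi$ is $\Tr F(H_0+sW_0)$, where $F=f*\log|\cdot|$. Cut off $F$ outside a fixed neighborhood of the spectra. Fourier inversion and Duhamel's formula then show that this term has derivative $\Tr(W_0F'(H_0))$ at $s=0$, and second derivative at most $C\|f\|_{C^3}$. The second term of $\phi$ has derivative $-\int fb$ at $s=0$, and second derivative at most $CX^2e^{2X^{14}}\|f\|_\infty$. Since $\phi(\pm\sqrt\epsilon)\ge0$, Taylor's formula yields
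\begin{align*}
 |\phi'(0)|\le\epsilon^{1/3}\|f\|_{C^3}.
\end{align*}
Now $a(E)=\int(\lambda-E)^{-1}d\mu(\lambda)$ for a real measure $\mu$, and $F'(\lambda)=\mathrm{p.v.}\int f(E)(\lambda-E)^{-1}dE$. Thus $\phi'(0)=\langle\sigma,f\rangle$, where $\sigma$ is the distribution $\Re(a-b)(\cdot+i0)$ on $J$. If $f$ has arbitrary sign and is supported in the middle half of $J$, we add a multiple of a cutoff function and obtain
\begin{align}\label{eq:sigma}
 |\langle\sigma,f\rangle|\le CX^6\epsilon^{1/3}\|f\|_{C^3}.
\end{align}

\emph{Step 3: continuation across $J$.} Let $\chi$ be a cutoff supported in the middle half of $J$ and equal to $1$ on its middle quarter. For $0<\Im E\le1$ put
\begin{align*}
 \mathcal C(E)=\frac1{\pi i}\Bigl\langle\sigma,\frac{\chi}{\,\cdot-E}\Bigr\rangle.
\end{align*}
Then $\Re\mathcal C$ has boundary value $\chi\sigma$, and \eqref{eq:sigma} gives
\begin{align}\label{eq:C}
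 |\mathcal C(E)|\le\epsilon^{1/4}(\Im E)^{-4}\le e^{-q-qL(E)}(\Im E)^{-4},\qquad E\in\D_1.
\end{align}
The real part of $\Phi=a-b-\mathcal C$ has zero distributional boundary value on the middle quarter of $J$. By Schwarz reflection, $\Phi$ extends holomorphically to a neighborhood of $\D_1$, with $|\Phi(\bar E)|=|\Phi(E)|$.

\emph{Step 4: the contradiction.} Let $\varpi$ be the harmonic measure of $\D_1$ at $E_1$. It is comparable to normalized arc length. At the points of $\partial\D_1$ with $|\Im E|\ge X^{-13}$, the bounds \eqref{eq:ab}, \eqref{eq:a} and \eqref{eq:C} give
\begin{align*}
 \log|\Phi(E)|\le-qL(E)+CX^{26}.
\end{align*}
The remaining arcs have harmonic measure $O(X^{-9})$. On them,
\begin{align*}
 \log|\Phi(E)|\le-qL(E)+Cq+4\log(1/|\Im E|).
\end{align*}
Since $\log|\Phi|$ is subharmonic,
\begin{align*}
 \log|\Phi(E_1)|\le-q\int L\,d\varpi+CX^{26}+CqX^{-9}.
\end{align*}
By the Thouless formula, $\int L\,d\varpi-L(E_1)$ is the integral against $\nu$ of the Green's function of $\D_1$ with pole at $E_1$. This Green's function is at least $c$ on $[E_0-r/2,E_0+r/2]$. So the difference is at least $cX^{-8}$, by Lemma~\ref{lem:dos}. As $q\ge X^{40}$, we conclude that
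\begin{align*}
 \log|\Phi(E_1)|\le-qL(E_1)-X^{31}.
\end{align*}
But \eqref{eq:ab} and \eqref{eq:C} give $|\Phi(E_1)|\ge\frac12e^{-qL(E_1)-X^9}$. So \eqref{eq:assume} is false.
\end{proof}

\subsection{Iteration}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
By continuity, convexity, integrality of slopes and compactness, there is $y_*\in(0,\varrho]$ such that $\kappa(y,E)\le K$ for $0\le y\le y_*$ and all real $E$ near $\J$. We apply the preceding results on a slightly larger compact interval with this property.

Let $X_j=T^j(1/\delta)$. We construct real $E^{(j)}$ and $y_j$ with
\begin{align}\label{eq:state}
 1/X_j\le y_j\le\varrho,\qquad\|G_{y_j}(E^{(j)})\|\le X_j,\qquad\kappa(y_j,E^{(j)})\le K-j.
\end{align}
Take $E^{(0)}=E$. Lemma~\ref{lem:heights}, with one fixed large $q$, provides $y_0\in[y_*/2,y_*]$ once $\delta$ is small.

Suppose that \eqref{eq:state} holds. If $\dist(E^{(j)},\Sigma)\ge X_j^{-2}$, we stop. Otherwise choose $E_0\in\Sigma$ within $X_j^{-2}$ of $E^{(j)}$. By \eqref{eq:stable},
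\begin{align*}
 \|G_{y_j}(E_0)\|\le2X_j,\qquad1\le\kappa(y_j,E_0)\le K-j.
\end{align*}
In particular $j<K$. Proposition~\ref{prop:drop}, with $X=2X_j$ and $q=Q(X_j^{41})$, gives $E^{(j+1)}$ within $2X_j^{-2}$ of $E^{(j)}$. Lemma~\ref{lem:heights}, with the denominator $Q(q^6)$, then gives $y_{j+1}\in[e^{-C_0q}/2,e^{-C_0q}]$ for which \eqref{eq:state} holds with $j+1$.

The process stops at some $j\le K$, and the total displacement is at most $4\delta^2\le\delta$. Hence $g(E,\delta)\ge X_K^{-2}$.

Under \eqref{eq:DC} we have $Q(s)\le Cs^\tau$, so $T(X)\le\exp(X^{990\tau^2})$ for large $X$. The last assertion follows because $\exp_j(X^a)^C\le\exp_j(X^{a'})$ for $j\ge1$, $a'>a>0$ and large $X$.
\end{proof}

\section{Turning points and nonreal zeros}\label{sec:turning}

From now on $\omega$ satisfies \eqref{eq:DC} and $E$ is real. We consider pairs $(V,E)$ such that $|E|\le M_0$, $|V|\le M_0$ for $|\Im z|\le8\varrho$, and $L(E)\ge L_*>0$. Constants and thresholds are uniform over this class.

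\subsection{Large deviations and good blocks}

After decreasing $\varrho$, there is $\theta\in(0,1)$ such that, for large $n$ and $|y|\le4\varrho$,
\begin{align}\label{eq:LDT}
 \begin{gathered}
 \log\|M_n(x+iy)\|\le nL(y,E)+n^{1-\theta},\\
 \mes\{x:\log|P_n(x+iy)|<nL(y,E)-n^{1-\theta}\}\le e^{-n^\theta}.
 \end{gathered}
\end{align}
These are the large deviation estimates of~\cite{BG,GS01} and~\cite[Proposition~2.11]{GS08}, combined with the polynomial rate of convergence of $L_n$ to $L$. See~\cite[\S2.3]{HS} and~\cite[\S2.3]{HSY} for complex phases and for the condition \eqref{eq:DC}.

Let $Z_n$ be the set of zeros of $P_n$ with $|\Im z|\le3\varrho$, and put $r=\exp(-n^{\theta/2})$. Jensen's formula and Cartan's estimate give three standard consequences of \eqref{eq:LDT}, cf.~\cite[\S\S2.3--2.4]{HSY}. Zeros are counted with multiplicity, and $|\Im z|\le2\varrho$.
\begin{itemize}
\item[(Z1)] $Z_n$ has at most $C_Zn$ elements.
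\item[(Z2)] $\D(z,1/n)$ contains at most $Cn^{1-\theta}$ of them.
\item[(Z3)] If $\dist(z,Z_n)\ge r$, then $\log|P_n(z)|\ge nL(\Im z,E)-Cn^{1-\theta/2}$.
\end{itemize}
Let $n$ be divisible by $4$. A \emph{block} is an interval $[k+1,k+n]$, and it is \emph{good} at $z$ if $\dist(z+k\omega,Z_n)\ge r$. A site is \emph{regular} at $z$ if it lies in the middle half of a good block, and \emph{singular} otherwise. An interval of length at least $n$ is \emph{regular} if all its sites are regular and its first and last blocks are good.

\begin{lemma}\label{lem:paving}
If $\Lambda$ is regular at $z$, then $|G_\Lambda(i,j)|\le e^{Cn-c|i-j|}$. If $\Lambda\subset\Lambda'$ are both regular and have a common endpoint $i$, then $|G_\Lambda(i,i)-G_{\Lambda'}(i,i)|\le e^{Cn-c|\Lambda|}$.
\end{lemma}

\begin{proof}
By \eqref{eq:cramer}, \eqref{eq:LDT} and (Z3), a good block $I$ satisfies $|G_I(i,j)|\le\exp(Cn^{1-\theta/2}-L_*|i-j|)$. Each $i\in\Lambda$ lies in a good block $I\subset\Lambda$ whose endpoints are either endpoints of $\Lambda$ or at distance at least $n/4$ from $i$. In the Poisson formula for $I$ at $i$, the boundary terms therefore have total weight at most $e^{-L_*n/5}$. The maximum principle gives invertibility of $H_\Lambda-E$, and iteration gives the first bound. The second follows from the first by the resolvent identity.
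\end{proof}

\subsection{Counting zeros}

Put $y_N=\exp(-N^{\theta/5})$.

\begin{lemma}\label{lem:count}
Let $N$ be large and $y_N\le Y\le\varrho/2$. Suppose that $[y_N,Y]$ contains $j$ turning points. Then there are $y\in[y_N/2,y_N)$ and $y'\in(Y,2Y)$ such that $|P_N|\ge e^{-N^2}$ at the heights $y$ and $y'$, and $P_N$ has at least $jN-C\sqrt N$ zeros with $y<\Im z<y'$.
\end{lemma}

\begin{proof}
Take $n=\sqrt N+O(1)$. Since $nr\ll y_N$, (Z1) lets us choose $y,y'$ at distance at least $2r$ from $\Im Z_n$. At all heights within $r$ of $y$ or $y'$, every block is good. There, for $l\ge n$, consider
\begin{align*}
 \mu_l(z)=\frac{P_{l+1}(z-\omega)}{P_l(z)}=\frac1{G_{[0,l]}(0,0)}=V(z)-E-G_{[1,l]}(1,1).
\end{align*}
By Lemma~\ref{lem:paving}, $e^{-Cn}\le|\mu_l|\le e^{Cn}$, and $\mu_l$ converges to a holomorphic function $\mu$ with $|\mu_l-\mu|\le e^{Cn-cl}$. In particular $|P_l|\ge e^{-Cnl}$, which gives the lower bound for $P_N$.

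At each of these heights, $l^{-1}\int\log|P_l|\,dx$ tends to $\int\log|\mu|\,dx$. By \eqref{eq:LDT} and the last lower bound, it also tends to $L$. So $\mu$ has winding number $-\kappa(y,E)$ at height $y$, and likewise at $y'$. For $l\ge Cn$, the functions $\mu_l$ have the same winding numbers as $\mu$. Each step from $P_l$ to $P_{l+1}$ then adds exactly $\kappa(y',E)-\kappa(y,E)\ge j$ zeros between the two lines.
\end{proof}

\subsection{The largest small turning point}

Let $\J\subset[-M_0,M_0]$ be an interval on which $L\ge L_*$. For $A\ge1$, let $B_N(A)$ be the set of $E\in\J$ that have a turning point in $[y_N,N^{-A}]$.

\begin{proposition}\label{prop:first}
For large $N$, the set $B_N(A)$ is covered by $N^7$ intervals of length $CN^{-A}$.
\end{proposition}

\begin{proof}
Choose a real trigonometric polynomial $\widetilde V$ of degree at most $N^4$ with $|V-\widetilde V|\le e^{-N^3}$ for $|\Im z|\le2\varrho$. Let $\widetilde P_N$ be its determinant. If $E\in B_N(A)$, then Lemma~\ref{lem:count} and Rouch\'e's theorem give a zero $z$ of $\widetilde P_N(\cdot,E)$ with $0<\Im z\le2N^{-A}$. In particular $\widetilde V$ is not constant.

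After multiplication by a power of $w=e^{2\pi iz}$, the function $\widetilde P_N$ is a polynomial of degree at most $2N^5$ in $w$ and $N$ in $E$. Its highest and lowest coefficients in $w$ are nonzero constants. The discriminant in $w$ of its squarefree part vanishes at no more than $N^7$ complex energies.

Suppose that none of these lies in $\D(E,R)$. Then $z$ continues to a holomorphic root $z(E')$ on this disk. By self-adjointness, $\Im z(E')\ne0$ for $\Im E'\ne0$. Since $\Im z(E)>0$, the harmonic function $\Im z$ is positive on both open half disks, and hence on the open disk. Harnack's inequality gives $0<\Im z(E+iR/2)\le6N^{-A}$. Thus $E+iR/2$ is an eigenvalue of a matrix whose imaginary part has norm at most $CN^{-A}$. So $R\le CN^{-A}$.
\end{proof}

\section{Separation of turning points}\label{sec:separation}

We now take $V=V_t$ as in \eqref{eq:random}, with $16\pi\varrho<\beta$. We choose $M_0$ so large that it bounds all $|V_t|$ on the strip and $[-M_0,M_0]$ contains a neighborhood of all their spectra.

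\begin{proposition}\label{prop:sep}
Given $L_*>0$, there is $A_1$ with the following property. Put $\rho_N=\exp(-(\log N)^{A_1})$. For large $N$, outside a set of $t$ of probability $N^{-2}$, no $E$ with $|E|\le M_0$ and $L(E)\ge L_*$ has two turning points in $[y_N,\rho_N]$.
\end{proposition}

Fix a pair $(t,E)$ in this class. We use blocks of length $n=4\lceil(\log N)^{4/\theta}\rceil$. Then $r\le\exp(-(\log N)^2)$, and \eqref{eq:DC} gives
\begin{align}\label{eq:orbit}
 \|j\omega\|_\T\ge\sqrt r,\qquad0<|j|\le10N.
\end{align}
We also fix an integer $B\ge40\tau+40$.

\subsection{Singular phases and local determinants}

Let $S$ be the set of $z$ with $|\Im z|\le\varrho$ at which the site $0$ is singular. For $z\in S$, there are $n/2$ integers $|k|\le n$ for which $Z_n$ meets $\D(z+k\omega,r)$. By \eqref{eq:orbit}, we may attach $n/2$ distinct zeros to $z$ in this way. Choose a maximal family of points $c_i\in S$ whose attached sets are disjoint. It has at most $2C_Z$ members by (Z1). Every $z\in S$ shares a zero with some $c_i$, so
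\begin{align}\label{eq:cover}
 S\subset\bigcup_i\bigcup_{|j|\le m}\D(c_i+j\omega,R)
\end{align}
holds with $(m,R)=(2n,2r)$.

Put $\ell=m^B$. Suppose that two disks $\D(c_i+j\omega,10R)$ with $|j|\le20\ell$ and different $i$ meet. Then we discard one of the two centers and replace $(m,R)$ by $(m+40\ell,21R)$, which preserves \eqref{eq:cover}. After at most $2C_Z$ repetitions we have \eqref{eq:cover} with $n\le m\le n^C$ and $r\le R\le Cr$, and
\begin{align}\label{eq:disjoint}
 \text{the disks }\D(c_i+j\omega,10R),\ |j|\le20\ell,\ \text{are pairwise disjoint}.
\end{align}
Here $\ell=m^B\le(\log N)^C$. Only phases near the real axis will matter, so we ignore the centers with $|\Im c_i|>\varrho/2$. We set
\begin{align*}
 \eta=\exp(-\sqrt\ell\,),
\end{align*}
and choose $A_1$, independently of $(t,E)$, so that $2\rho_N<\eta$.

For $z\in\D(c_i,8R)$, it follows from \eqref{eq:cover} and \eqref{eq:disjoint} that the singular sites in $[-10\ell,10\ell]$ lie in $[-m,m]$. There are none if $|z-c_i|>R$. By (Z1), all but $C_Zn$ of the blocks in $[-3\ell,3\ell]$ are good on the whole disk. We can therefore choose $-u,v\in[m,Cm]$ and $-u',v'\in[\ell,2\ell]$, depending on $i$, such that the \emph{flanks} $[u',u-1]$ and $[v+1,v']$ are regular throughout $\D(c_i,8R)$. Define
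\begin{align*}
 p_i=\frac{P_{[u',v']}}{P_{[u',u-1]}P_{[v+1,v']}}.
\end{align*}
This is the determinant of the Schur complement on the \emph{core} $[u,v]$. That matrix is $H_{[u,v]}-E$, with $G_{[u',u-1]}(u-1,u-1)$ and $G_{[v+1,v']}(v+1,v+1)$ subtracted from its first and last diagonal entries. By Lemma~\ref{lem:paving}, $p_i$ is holomorphic and $|p_i|\le e^{Cm}$ on $\D(c_i,8R)$.

For $R<|z-c_i|\le8R$, the interval $[u',v']$ is regular. The inverse of the Schur complement is then a submatrix of $G_{[u',v']}$, so $|p_i|\ge e^{-m^3}$. Divide $p_i$ by the monic polynomial with the same zeros, and compare the circles of radii $2R$ and $8R$. The maximum principle shows that $p_i$ has at most $2m^3$ zeros, all in $\D(c_i,R)$. The minimum principle then gives
\begin{align}\label{eq:plower}
 |p_i(z)|\ge e^{-m^3}\prod_{p_i(\zeta)=0}|z-\zeta|,\qquad z\in\D(c_i,8R).
\end{align}

We list the zeros of all the $p_i$ with multiplicity, and call the entries of this list \emph{roots}. The \emph{translates} of a root $\zeta$ are the points $\zeta-l\omega$, $1\le l\le N$. Two entries of the list are \emph{linked} if they have translates in a common disk $\D(x,20\eta)$ with $x$ real.

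\subsection{Two turning points force two resonances}

\begin{lemma}\label{lem:linked}
If $[y_N,\rho_N]$ contains two turning points, then there are at least two linked pairs.
\end{lemma}

\begin{proof}
Call $x\in\T$ \emph{admissible} if the first and last blocks of $[1,N]$ are good throughout $\D(x,2R)$, and $|x+l\omega-c_i|\ge4R$ for all $i$ and all $l$ within $3\ell$ of $1$ or $N$. The other $x$ lie in $C\ell$ intervals of length $CR$. By (Z2) at scale $N$, at most $C\ell N^{1-\theta}$ zeros of $P_N$ with $|\Im z|<\eta$ have an inadmissible real part.

Let $x$ be admissible, and let $\mathcal T$ be the set of $(i,l)$ with $1\le l\le N$ and $|x+l\omega-c_i|<4R$. Each $i$ occurs at most once, by \eqref{eq:orbit}. The values of $l$ are more than $20\ell$ apart, by \eqref{eq:disjoint}.

Let $z\in\D(x,2R)$. By \eqref{eq:cover}, all singular sites of $[1,N]$ lie in the cores of the $p_i$ shifted by $l$, where $(i,l)\in\mathcal T$. The complement of these cores in $[1,N]$ consists of regular intervals, which contain the adjacent shifted flanks. Take the Schur complement of $H_{[1,N]}-E$ on the union of the cores. By Lemma~\ref{lem:paving}, it differs from the direct sum of the individual Schur complements by $O(e^{Cn-c\ell})$. Hence, on $\D(x,2R)$, the function $P_N$ is a nonvanishing holomorphic multiple of
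\begin{align*}
 \prod_{(i,l)\in\mathcal T}p_i(z+l\omega)+O(e^{-c\ell}).
\end{align*}
For $s\in\{\eta,10\eta\}$, choose $s'\in(s,2s)$ so that the circle $|z-x|=s'$ stays at distance $\eta/m^4$ from the zeros of the product. By \eqref{eq:plower}, the product is at least $\exp(-Cm^3\sqrt\ell\,)\gg e^{-c\ell}$ on this circle. By Rouch\'e's theorem, the number of zeros of $P_N$ in $\D(x,s')$ equals the number of roots with a translate in this disk.

Suppose that there is at most one linked pair. Let $z=x+iy$ be a zero of $P_N$ with $0<y<\eta$ and $x$ admissible. Then $\bar z$ is also a zero, so $\D(x,2\eta)$ contains translates of two roots. These form the linked pair $\{\zeta,\zeta'\}$. Assign to $z$ the integer $l\in[1,N]$ with $|\zeta-l\omega-x|\le2\eta$.

At most two roots have translates in $\D(x,20\eta)$. So $z$ and $\bar z$ are simple, and they are the only zeros in $\D(x,10\eta)$. Hence the assignment is injective, and $P_N$ has at most $N+C\ell N^{1-\theta}$ zeros with $0<\Im z<\eta$. But Lemma~\ref{lem:count} provides at least $2N-C\sqrt N$ of them.
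\end{proof}

\subsection{The probability of two resonances}

\begin{proof}[Proof of Proposition~\ref{prop:sep}]
Suppose that $(t,E)$ has two turning points in $[y_N,\rho_N]$. Two linked pairs involve $k\in\{3,4\}$ roots. Each of these is within $C\eta$ of a real \emph{node} $\xi=x_a+j\omega$, where $|j|\le3N$ and $x_a$ is one of $k-2$ points of $\eta\Z\cap[0,1]$. Choose also $E'\in\eta\Z$ within $\eta$ of $E$.

Group the nodes according to the function $p_i$ to which their roots belong. For each group $\xi_1,\xi_2,\dots$ form the divided differences
\begin{align*}
 p_i[\xi_1],\quad p_i[\xi_1,\xi_2],\quad\dots
\end{align*}
at the energy $E'$, using derivatives if nodes coincide. Together they form a vector $F(t)\in\R^k$. As a function of $t$, it is determined by the following \emph{data}: the integers $m,k$, the energy $E'$, the grouped nodes, and the integers $u',u,v,v'$ of each group. For given $m$ and $k$, there are at most
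\begin{align}\label{eq:data}
 N^C\eta^{1-k}
\end{align}
choices of data.

Put $D=\lceil m^{4\tau+3}\rceil$ and $Y=\exp(D^2)$. We regard $F$ as a function of the coefficients in \eqref{eq:random} of index at most $D$. We claim that at our point $t$:
\begin{itemize}
\item[(i)] $F$ is holomorphic and bounded by $Y$ on the polydisk of radius $1/Y$ about $t$;
\item[(ii)] $|F(t)|\le Y\eta$;
\item[(iii)] some $k\times k$ minor of the derivative of $F$ has modulus at least $1/Y$.
\end{itemize}

The resolvents of the flanks have norm at most $e^{Cn}$. By a Neumann series, $p_i$ remains holomorphic and bounded by $e^{Cm}$ on $\D(c_i,8R)$ under complex perturbations of $V$ and $E$ of size $e^{-Cn}$. Divided differences are Cauchy integrals, and $R\ge e^{-n}$. This gives (i). It also gives (ii), because the divided differences at the roots themselves vanish at the energy $E$.

We prove (iii) at the energy $E$. Passing to $E'$ changes the derivative by $O(e^{Cm}\eta)$, which is negligible. Let $\Delta_j(z)$ be the derivative of $p_i$ with respect to the potential at site $j$. A perturbation $w$ of $V$ changes $p_i$ to first order by
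\begin{align}\label{eq:var}
 \sum_jw(z+j\omega)\Delta_j(z).
\end{align}
The Schur complement formula and Lemma~\ref{lem:paving} give $|\Delta_j|\le e^{Cm-c|j|}$ on $\D(c_i,8R)$. On the core, $\Delta_j=\phi_-(j)\phi_+(j)$, where
\begin{align*}
 \phi_-(j)=P_{[u',j-1]}/P_{[u',u-1]},\qquad\phi_+(j)=P_{[j+1,v']}/P_{[v+1,v']}.
\end{align*}
These solve the eigenvalue equation, with $\phi_-(u)=\phi_+(v)=1$. At a root they are proportional. There, $|\Delta_0|+|\Delta_1|$ is the product of the norms of the two vectors $(\phi_\pm(0),\phi_\pm(1))$, and so it is at least $e^{-Cm}$. By Cauchy's estimate, the same holds at the nodes.

Fix a node $\xi_e$ in the group of $p_i$, and choose $\sigma\in\{0,1\}$ with $|\Delta_\sigma(\xi_e)|\ge e^{-Cm}$. Put $\delta_m=c_\omega(2m^2)^{-\tau}/3$. Call a pair $(i',j)$ with $|j|\le m^2$ \emph{near} if $|c_{i'}+j\omega-c_i-\sigma\omega|\le\delta_m$. By \eqref{eq:DC}, each $i'$ occurs in at most one near pair.

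Let $\mathcal Y$ be the list consisting of $\xi_1+\sigma\omega,\dots,\xi_{e-1}+\sigma\omega$, and of the points $\xi+j\omega$, where $\xi$ is a node of another group $i'$ and $(i',j)$ is near. It has at most three entries. Define
\begin{align*}
 w(z)=\cos^{D'}\bigl(\pi(z-\xi_e-\sigma\omega)\bigr)\prod_{\xi\in\mathcal Y}\sin\pi(z-\xi),
\end{align*}
where $D'\in\{D,D+1\}$ makes the total number of factors even. This is a real trigonometric polynomial of degree at most $D$, and $|w|\le2$ for $|\Im z|\le10R$. Consider the contribution of the site $j$ in \eqref{eq:var} to the divided differences of a group $i'$.
\begin{itemize}
\item The sites $|j|>m^2$ contribute $O(e^{-cm^2})$, by the decay of $\Delta_j$.
\item If $|j|\le m^2$ and $(i',j)$ is not near, then $|w|\le Ce^{-cD\delta_m^2}\le e^{-m^2}$ on $\D(c_{i'}+j\omega,8R)$. These sites also contribute $O(e^{-cm^2})$.
\item If $(i',j)$ is near and $i'\ne i$, then $w(\cdot+j\omega)$ vanishes at all nodes of the group, with multiplicity. The contribution is zero.
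\item The pair $(i,\sigma)$ contributes zero to the first $e-1$ divided differences. By \eqref{eq:disjoint}, its contribution to the $e$th has modulus at least $cR^3|\Delta_\sigma(\xi_e)|\ge e^{-Cm}$.
\end{itemize}
The derivatives of $F$ in these $k$ directions thus form a triangular matrix, up to $O(e^{-cm^2})$. Its entries are at most $e^{Cm}$, and its diagonal entries are at least $e^{-Cm}$ in modulus. In the coordinates $t$, each direction has norm at most $e^{CD}$. The Cauchy--Binet formula now gives (iii).

Fix the data and the coefficients of index greater than $D$. Partition the cube of the remaining coefficients into cubes of side about $Y^{-C_2}$, where $C_2$ is a large absolute constant. Suppose that one of these contains a point satisfying (i) and (iii). By Cauchy's estimate, the derivative of $F$ is almost constant on it. On every slice parallel to the $k$ coordinates of the minor, $F$ is therefore injective, and its inverse has Lipschitz constant at most $Y^C$. So $|F|\le Y\eta$ holds on a part of the slice of measure at most $(Y^C\eta)^k$.

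Summing over the cubes, the set of $t$ satisfying (i)--(iii) has probability at most $Y^{CD}\eta^k\le\exp(D^4)\eta^k$. By \eqref{eq:data}, the total probability is at most
\begin{align*}
 \sum_{m\ge n}N^C\exp\bigl(D^4-m^{B/2}\bigr)\le N^{-2}.
\end{align*}
Here we used $B/2>16\tau+13$ and $n\ge(\log N)^4$.
\end{proof}

\section{The gaps near a typical energy}\label{sec:final}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
(1) The lower bound follows from Theorem~\ref{thm:lower}, since $\kappa$ is upper semicontinuous. By the Borel--Cantelli lemma, almost every $t$ satisfies the conclusion of Proposition~\ref{prop:sep} for each rational $L_*>0$ and all large $N$. Fix such a $t$.

It suffices to treat the interior of a compact interval $\J\subset\mathcal O_+\cap[-M_0,M_0]$. By Proposition~\ref{prop:first}, the set of $E$ with $\dist(E,B_N(A))\le N^{-A}$ for infinitely many $N$ has Hausdorff dimension at most $8/A$. The intersection of these sets over $A\in\mathbb N$ has dimension zero. Let $E_0\in\Sigma$ be an interior point of $\J$ outside this intersection, and put $K=\kappa(E_0)\ge1$. There are $A$ and a large $N_0$ such that
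\begin{align}\label{eq:typical}
 \dist(E_0,B_N(A))>N^{-A},\qquad N\ge N_0.
\end{align}

Choose $0<y_*\le N_0^{-A}$ so small that $L(\cdot,E_0)$ is affine on $[0,2y_*]$. By continuity, convexity and integrality, $\kappa(y_*,E)=K$ for $E$ near $E_0$. Let $\delta$ be small, and let $E\notin\Sigma$ with $|E-E_0|\le\delta$. By \eqref{eq:flat}, $\kappa(E)=0$. So there are exactly $K$ turning points $\gamma_1\le\dots\le\gamma_K$ in $(0,y_*]$. By \eqref{eq:flat} again,
\begin{align}\label{eq:gapgamma}
 \dist(E,\Sigma)\le M_V\gamma_1.
\end{align}

Let $N=\lfloor\delta^{-1/A}\rfloor$. By \eqref{eq:typical}, $E\notin B_{N'}(A)$ for $N_0\le N'\le N$. The corresponding intervals $[y_{N'},N'^{-A}]$ cover $[y_N,y_*]$. Hence $\gamma_K<y_N$, and so
\begin{align*}
 1/\gamma_K\ge\exp(\delta^{-c}).
\end{align*}
For $j<K$, let $N_j$ be the largest integer with $\gamma_{j+1}\le\rho_{N_j}$. It is large when $\delta$ is small. Proposition~\ref{prop:sep} gives $\gamma_j<y_{N_j}$, and therefore
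\begin{align*}
 \log\log(1/\gamma_j)\ge c\bigl(\log(1/\gamma_{j+1})\bigr)^{1/A_1}.
\end{align*}
Consequently, $1/\gamma_{j+1}\ge\exp_i(\delta^{-c})$ with $i\ge1$ implies $1/\gamma_j\ge\exp_{i+1}(\delta^{-c'})$ for some $c'>0$. After $K-1$ steps we obtain $1/\gamma_1\ge\exp_K(\delta^{-c})$, with a smaller $c$. Together with \eqref{eq:gapgamma}, this is the upper bound.

(2) The potential $V_0$ defines an almost Mathieu operator with coupling $2$ and frequency $K\omega$. Its spectrum $\Sigma_0$ has measure $4$, see~\cite{AK}. Its Lyapunov exponent is at least $\log2$ at all energies, and $L(y,E)=\log2+2\pi K|y|$ on $\Sigma_0$, see~\cite[Appendix~A]{Avila}.

For small $\varepsilon_0$, continuity gives $L\ge1/2$ on $\J=[-7,7]$ for every $t$. Proposition~\ref{prop:first} then holds with uniform constants. So we can fix $N_0$, independent of $t$ and $\varepsilon_0$, such that $\bigcup_{N\ge N_0}B_N(10)$ has measure less than $1$. After decreasing $\varepsilon_0$, continuity and compactness give $\kappa(N_0^{-10},E)=K$ for all $E\in\Sigma_0$ and all $t$.

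If $E\in\Sigma_0$ lies outside the above union, it has no turning point in $(0,N_0^{-10}]$. Hence $\kappa(E)=K$, and $E\in\Sigma$ by \eqref{eq:flat}. These energies have measure at least $3$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Avila} A. Avila, \emph{Global theory of one-frequency Schr\"odinger operators}, Acta Math. 215 (2015), 1--54.
\bibitem{AJ} A. Avila, S. Jitomirskaya, \emph{The Ten Martini Problem}, Ann. of Math. 170 (2009), 303--342.
\bibitem{AJS} A. Avila, S. Jitomirskaya, C. Sadel, \emph{Complex one-frequency cocycles}, J. Eur. Math. Soc. 16 (2014), 1915--1935.
\bibitem{AK} A. Avila, R. Krikorian, \emph{Reducibility or nonuniform hyperbolicity for quasiperiodic Schr\"odinger cocycles}, Ann. of Math. 164 (2006), 911--940.
\bibitem{BG} J. Bourgain, M. Goldstein, \emph{On nonperturbative localization with quasi-periodic potential}, Ann. of Math. 152 (2000), 835--879.
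\bibitem{BJ} J. Bourgain, S. Jitomirskaya, \emph{Continuity of the Lyapunov exponent for quasiperiodic operators with analytic potential}, J. Stat. Phys. 108 (2002), 1203--1218.
\bibitem{FK} B. Fuglede, R. Kadison, \emph{Determinant theory in finite factors}, Ann. of Math. 55 (1952), 520--530.
\bibitem{Furman} A. Furman, \emph{On the multiplicative ergodic theorem for uniquely ergodic systems}, Ann. Inst. H. Poincar\'e Probab. Statist. 33 (1997), 797--815.
\bibitem{GJ} L. Ge, S. Jitomirskaya, \emph{Supercritical Anderson localization for Diophantine frequencies}, arXiv:2612.25132.
\bibitem{GJY} L. Ge, S. Jitomirskaya, J. You, \emph{The Robust Ten Martini Problem}, arXiv:2609.15812.
\bibitem{GJYsuper} L. Ge, S. Jitomirskaya, J. You, \emph{The Supercritical Ten Martini Problem}, arXiv:2611.13068.
\bibitem{GYZ} L. Ge, J. You, Q. Zhou, \emph{Sharp spectral gaps, arithmetic localization, and reducibility via resonance analysis}, arXiv:2407.05490.
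\bibitem{GS01} M. Goldstein, W. Schlag, \emph{H\"older continuity of the integrated density of states for quasi-periodic Schr\"odinger equations and averages of shifts of subharmonic functions}, Ann. of Math. 154 (2001), 155--203.
\bibitem{GS08} M. Goldstein, W. Schlag, \emph{Fine properties of the integrated density of states and a quantitative separation property of the Dirichlet eigenvalues}, Geom. Funct. Anal. 18 (2008), 755--869.
\bibitem{GS11} M. Goldstein, W. Schlag, \emph{On resonances and the formation of gaps in the spectrum of quasi-periodic Schr\"odinger equations}, Ann. of Math. 173 (2011), 337--475.
\bibitem{HS} R. Han, W. Schlag, \emph{Avila's acceleration via zeros of determinants, and applications to Schr\"odinger cocycles}, arXiv:2212.05988.
\bibitem{HSY} R. Han, W. Schlag, F. Yang, \emph{Cantor spectrum at a fixed Diophantine frequency}, arXiv:2611.31904.
\bibitem{JKS} S. Jitomirskaya, D. Koslover, M. Schulteis, \emph{Continuity of the Lyapunov exponent for analytic quasiperiodic cocycles}, Ergodic Theory Dynam. Systems 29 (2009), 1881--1905.
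\bibitem{Johnson} R. Johnson, \emph{Exponential dichotomy, rotation number, and linear differential operators with bounded coefficients}, J. Differential Equations 61 (1986), 54--78.
\bibitem{LYZZ} M. Leguil, J. You, Z. Zhao, Q. Zhou, \emph{Asymptotics of spectral gaps of quasi-periodic Schr\"odinger operators}, arXiv:1712.04700.
\bibitem{LWWZ} X. Li, D. Wang, Z. Wang, Q. Zhou, \emph{Acceleration and gap collapse: effective dispersion in quasiperiodic Schr\"odinger operators}, arXiv:2611.35528.
\bibitem{Puig} J. Puig, \emph{Cantor spectrum for the almost Mathieu operator}, Comm. Math. Phys. 244 (2004), 297--309.
\end{thebibliography}

\end{document}
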